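# Derived equivalence classes of symplectic reflection algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a complex symplectic vector space, $G\subset\mathrm{Sp}(V)$ a finite group, and $H_c$ the corresponding symplectic reflection algebra at $t=1$. We classify these algebras up to derived equivalence and up to isomorphism, with no restriction on $V$, $G$ or $c$. The derived category determines the pair $(V,G)$, and it determines $c$ exactly up to the symmetries of this pair, the linear characters of $G$ and an affine Weyl group. For simple algebras this is also the Morita classification. The parameter is recovered from the top cup power of the $2$-cochain which defines $H_c$.

## 1. Introduction

**1.1.** Outside section 4 we work over $\mathbb C$. Isomorphisms and equivalences are linear over the ground field, and $D^b(H)$ is the bounded derived category of finitely generated left $H$-modules.

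For a finite group $G$, we write $R(G)$ for the ring of virtual characters, $R(G)_{\mathbb C}$ for the space of class functions and $\mathrm{reg}_G$ for the regular character. We put $f^\vee(g)=f(g^{-1})$ and $\langle f,h\rangle=|G|^{-1}\sum_g f(g)h^\vee(g)$. The determinant $\det f$ of $f\in R(G)$ is a linear character.

**1.2.** A *pair* $(V,G)$ consists of a symplectic space $(V,\omega)$ of dimension $2n>0$ and a finite subgroup $G\subset\mathrm{Sp}(V)$. An isomorphism of pairs is a symplectic isomorphism which carries one group onto the other.

Let $d(g)=\dim(1-g)V$, and let $\mathcal S$ be the set of $s\in G$ with $d(s)=2$. For $s\in\mathcal S$, let $\omega_s$ be the $2$-form with kernel $V^s$ which agrees with $\omega$ on $(1-s)V$. A *parameter* is a conjugation-invariant function $c:\mathcal S\to\mathbb C$. The symplectic reflection algebra $H_c=H_c(V,G)$ is the quotient of $TV\rtimes G$ by the relations
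$$uv-vu=\kappa(u,v),\qquad \kappa=\omega+\sum_{s\in\mathcal S}c(s)\,\omega_s\,s\ \in\ \hom(\Lambda^2V,\mathbb CG).\tag{1}$$

Etingof and Ginzburg [EG] prove that $\operatorname{gr}H_c=\operatorname{Sym}V\rtimes G$ when $V$ is given degree $1$ and $G$ degree $0$. Hence $H_c$ is a prime Noetherian algebra of finite global dimension and of Gel'fand–Kirillov dimension $2n$. For $c=0$ it is the crossed product $A_n\rtimes G$ of the Weyl algebra with $G$.

**1.3.** The problem of telling these algebras apart is older than their definition. For $n=1$ and $G=\{\pm1\}$, their spherical subalgebras are the minimal primitive quotients of $U(\mathfrak{sl}_2)$. These were classified up to isomorphism by Dixmier [D], and up to Morita equivalence by Stafford [St] and Hodges [H].

Berest, Etingof and Ginzburg posed the problem for Coxeter groups [BEG1, Conjecture 8.12]. They solved it for symmetric groups and transcendental parameters [BEG2] using, like Hodges, the trace $K_0\to HH_0$. Tikaradze used reduction modulo large primes to treat generic parameters for $n=1$ [T2]. He then solved the Morita problem for direct products of subgroups of $\mathrm{SL}_2(\mathbb C)$ and for further parameters in type A [T3]. The problem for a general pair is raised in [T3], and we know of no published solution for other groups.

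**1.4.** More is known about constructing equivalences. Crawley-Boevey and Holland [CBH] found reflection functors for $n=1$. Losev [L3], proving a conjecture of Rouquier, showed for every pair that parameters with integral difference give derived equivalent algebras. Our purpose is to show that Losev's results, together with the obvious isomorphisms, account for all derived equivalent pairs of symplectic reflection algebras.

**1.5.** For $s\in\mathcal S$, the pointwise stabilizer $\Gamma$ of $V^s$ in $G$ is a non-trivial finite subgroup of $\mathrm{SL}(U)$, where $U=(1-s)V$. We call these the *Kleinian subgroups* of $G$. The sets $\Gamma\setminus1$ partition $\mathcal S$, and two elements of $\Gamma\setminus1$ which are conjugate in $G$ are conjugate in the normalizer $N_\Gamma$.

Put $c(1)=1$. A parameter then amounts to the choice, for one $\Gamma$ in each conjugacy class, of an $N_\Gamma$-invariant function $c_\Gamma$ on $\Gamma$ with $c_\Gamma(1)=1$. Sums and products over $\Gamma$ will run over such representatives.

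Let $\Delta\in R(\Gamma)$ be given by $\Delta(g)=\det(1-g|_U)$. The maps
$$s_\rho(f)=f-\langle f,\rho\rangle\,\Delta\rho,\qquad \rho\text{ an irreducible character of }\Gamma,\tag{2}$$
preserve $f(1)$ and generate an affine Weyl group $W^a_\Gamma$ acting on $R(\Gamma)_{\mathbb C}$. Let $(W^a_\Gamma)^{N_\Gamma}$ be the subgroup of elements which commute with $N_\Gamma$. Then $W^a(G)=\prod_\Gamma(W^a_\Gamma)^{N_\Gamma}$ acts on parameters by affine transformations.

**1.6. Theorem.** *Let $H=H_c(V,G)$ and $H'=H_{c'}(V',G')$, with arbitrary pairs and parameters.*

*(a) The triangulated categories $D^b(H)$ and $D^b(H')$ are equivalent if and only if the two pairs can be identified by an isomorphism in such a way that*
$$c'=\chi\cdot w(c)$$
*for some linear character $\chi$ of $G$ and some $w\in W^a(G)$.*

*(b) The algebras $H$ and $H'$ are isomorphic if and only if this can be done with $w=1$.*

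*(c) If $H$ is simple, then $H$ and $H'$ are Morita equivalent if and only if the condition in (a) holds.*

For non-simple $H$ the condition in (a) remains necessary for Morita equivalence. We do not determine when it is sufficient.

**1.7.** The starting point is Suárez-Álvarez's computation of the algebra $HH^\bullet(A_n^G)$ [SA]. On the Koszul complex the cup product is an exterior product of forms, and the product of the classes attached to $g$ and $h$ survives only when $d(gh)=d(g)+d(h)$. We apply this to the cochain $\kappa$. Its top power $\kappa^n$ turns out to span the kernel of the Chern character $K_0(H_c)_{\mathbb C}\to HC_{2n-2}(H_c)$, so it is a derived invariant. Additivity of $d$ forces the coefficient of $s\in\mathcal S$ in $\kappa^n/\omega^n$ to be exactly $c(s)$.

It remains to control the action of an equivalence on $K_0$. We do this modulo a prime at which both algebras become derived equivalent to crossed products of Weyl algebras. Recovering a group from étale coverings of the centre modulo $p$ is an idea of Tikaradze [T1], and the equivariant splitting of the Weyl algebra used in 4.7 follows Bezrukavnikov and Kaledin [BK].

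**1.8.** Section 2 deduces the sufficiency of the conditions from Losev's results, and reduces their necessity to two statements about $K_0$. These are proved in sections 3 and 4. Section 5 makes the theorem explicit for reflection groups and for a group of order $32$.

## 2. The action of derived equivalences on $K_0(H_c)$

**2.1.** Fix a Kleinian subgroup $\Gamma$. By McKay's observation, $\langle\Delta\rho,\sigma\rangle$ is an affine Cartan matrix of type A, D or E. We recall the standard consequences.

The lattice $Q_\Gamma=\Delta R(\Gamma)$, with the form $(\Delta f,\Delta h)=\langle\Delta f,h\rangle$, is the root lattice of the finite root system, with simple roots $\Delta\rho$ for $\rho\ne1$. The weight lattice is $P_\Gamma=\{f\in R(\Gamma):f(1)=0\}$, and $\det$ identifies $P_\Gamma/Q_\Gamma$ with the group of linear characters of $\Gamma$.

The $s_\rho$ with $\rho\neq1$ generate the finite Weyl group $W_\Gamma$. Under $f\mapsto f-1$, the action of $W^a_\Gamma$ on the hyperplane $f(1)=1$ becomes the usual action of $Q_\Gamma\rtimes W_\Gamma$. The fundamental alcove is defined by the inequalities $\langle f,\rho\rangle>0$. It contains $\mathrm{reg}_\Gamma/|\Gamma|$, so
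$$\text{the stabilizer of }\mathrm{reg}_\Gamma\text{ in }W^a_\Gamma\text{ is trivial.}\tag{3}$$

An isometry of $Q_\Gamma$ is the product of an element of $W_\Gamma$ and an automorphism of the Dynkin diagram. In each of the types A, D, E, the diagram automorphisms act faithfully on $P_\Gamma/Q_\Gamma$. Therefore
$$\text{an isometry }u\text{ of }Q_\Gamma\text{ with }\det u(f)=\det f\text{ for all }f\in P_\Gamma\text{ lies in }W_\Gamma.\tag{4}$$

**2.2.** Let $W^e_\Gamma\cong P_\Gamma\rtimes W_\Gamma$ be the group of additive automorphisms of $R(\Gamma)$ which preserve $f(1)$ and act on $P_\Gamma$ by an element of $W_\Gamma$. Its subgroup $W^a_\Gamma$ consists of those $w$ with $\det w(1)=1$. By (4), multiplication by a linear character belongs to $W^e_\Gamma$.

We call an additive automorphism $\Theta$ of $R(G)$ *admissible* if, for every Kleinian subgroup $\Gamma$, there is $u_\Gamma\in W^e_\Gamma$ such that $(\Theta f)|_\Gamma=u_\Gamma(f|_\Gamma)$ for all $f$. Admissible automorphisms form a group, and the notion is preserved by isomorphisms of pairs.

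Given such a $\Theta$, let $\chi=\det\Theta(1)$. Then $w_\Gamma=\chi^{-1}u_\Gamma$ lies in $W^a_\Gamma$. The function $w_\Gamma(\mathrm{reg}_\Gamma)$ is the restriction of a class function on $G$, so it is $N_\Gamma$-invariant. Thus $w_\Gamma$ and its conjugates under $N_\Gamma$ agree on $\mathrm{reg}_\Gamma$, and by (3) they coincide. We conclude that
$$(\Theta f)|_\Gamma=\chi\cdot w_\Gamma(f|_\Gamma),\qquad (w_\Gamma)_\Gamma\in W^a(G).\tag{5}$$

**2.3.** Put $Q(G)=\bigoplus_\Gamma Q_\Gamma^{N_\Gamma}$ and $W(G)=\prod_\Gamma W_\Gamma^{N_\Gamma}$, so that $W^a(G)=Q(G)\rtimes W(G)$. Restricting functions to $\mathcal S$, we regard $Q(G)$ as a lattice whose complexification is the space of parameters.

Let $X\to V/G$ be a $\mathbb Q$-factorial terminalization. Restriction to the minimal resolutions of the transversal Kleinian singularities identifies $H^2(X^{\mathrm{reg}},\mathbb C)$ with $\bigoplus_\Gamma(P_\Gamma\otimes\mathbb C)^{N_\Gamma}$. Losev attaches to $c$ the class $\lambda(c)=(c_\Gamma-1)_\Gamma$ [L2, §3.7], up to the diagram automorphism $\rho\mapsto\rho^\vee$, which is immaterial here. Writing $e$ for the averaging idempotent of $G$, we use the following results of his.

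1. If $\lambda(c')-\lambda(c)$ is the class of a line bundle on $X^{\mathrm{reg}}$, then $D^b(H_c)\simeq D^b(H_{c'})$ [L3, Theorem 1.2].
2. If $w\in W(G)$, then $eH_ce\cong eH_{w(c)}e$ ([L2, §3]; see also [L3, §2.3]).
3. The algebra $H_c$ is simple for $c$ outside a countable union of proper subvarieties [L1, Theorem 4.2.1].

**2.4.** We can now prove sufficiency in (a) and (b). The substitution $g\mapsto\chi(g)g$ gives $H_c\cong H_{\chi c}$.

Each $N_\Gamma$-orbit of exceptional curves in the resolution of $U/\Gamma$ sweeps out a divisor of $X$. Its class is, up to sign, the sum of the corresponding simple roots. These sums generate $Q(G)$, so
$$D^b(H_c)\simeq D^b(H_{c+\beta})\qquad\text{for }\beta\in Q(G).\tag{6}$$

By the third result above, $1\in H_ceH_c$ at the generic point of the space of parameters, and hence on a dense open set $\Omega$. There $H_c$ is Morita equivalent to $eH_ce$. Given $c$ and $w\in W(G)$, the Zariski dense set $c+Q(G)$ contains a point $c_1\in\Omega\cap w^{-1}\Omega$. Then $H_{c_1}$ and $H_{w(c_1)}$ are Morita equivalent, and $w(c_1)\in w(c)+Q(G)$. By (6), $D^b(H_c)\simeq D^b(H_{w(c)})$.

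**2.5.** We turn to necessity. By Quillen's theorem on filtered rings [Q], the map $E\mapsto H_c\otimes_{\mathbb CG}E$ identifies $R(G)$ with $K_0(H_c)$. If $H$ and $H'$ are derived equivalent, there is a *standard* equivalence $\Phi$, given by a two-sided tilting complex [R1, R2]. It induces an isomorphism $\Phi_*$ on $K_0$ and isomorphisms on cyclic homology, compatible with the Chern character [K].

We shall prove the following two statements.

**(A)** *The kernel of $\mathrm{ch}:R(G)_{\mathbb C}\to HC_{2n-2}(H_c)$ is a line. It is spanned by a class function $\varpi_c$ with $\varpi_c(1)=1$ and $\varpi_c(s)=c(s^{-1})$ for $s\in\mathcal S$.*

**(B)** *If $\Phi:D^b(H)\to D^b(H')$ is a standard equivalence, the two pairs can be identified by an isomorphism in such a way that $\Phi_*$ or $-\Phi_*$ is admissible.*

**2.6.** Assume these, make the identification in (B), and let $\Theta=\pm\Phi_*$ be admissible. If $\mathcal S$ is empty there is nothing more to prove. Otherwise $\Theta$ preserves the value at $1$, so (A) gives $\Theta\varpi_c=\varpi_{c'}$. By (5),
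$$(c'_\Gamma)^\vee=\chi\cdot w_\Gamma(c_\Gamma^\vee)\qquad\text{for all }\Gamma.$$
The involution $f\mapsto f^\vee$ permutes the reflections (2) and commutes with $N_\Gamma$, so it normalizes $W^a(G)$. This gives (a).

If $\Phi$ comes from an isomorphism of algebras, $\Phi_*$ fixes the class $\mathrm{reg}_G$ of the free module. Then $\Theta=\Phi_*$, each $w_\Gamma$ fixes $\mathrm{reg}_\Gamma$, and $w_\Gamma=1$ by (3). This gives (b).

**2.7.** To obtain (c), suppose that $H$ is simple and let $T$ be a two-sided tilting complex of $H'$-$H$-bimodules. Its inverse is $T^*=\mathrm{RHom}_{H}(T,H)$. By (a), $\dim V'=2n$.

The cohomology bimodules of $T$ and $T^*$ are finitely generated on each side. The $H$-torsion submodule of such a bimodule is finitely generated over $H'$, so it has non-zero annihilator in $H$, and therefore vanishes. Tensoring with the quotient ring of $H$, we see that $T^*$ has cohomology precisely in the degrees opposite to those of $T$.

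Let $a\ge b$ be the extreme degrees in which $T$ has cohomology. Let $M$ be the cohomology of $T$ in degree $a$, and $N$ that of $T^*$ in degree $-b$. Both have Gel'fand–Kirillov dimension $2n$ over $H$, hence also over $H'$ [KL, Corollary 5.4]. So they are not torsion over $H'$, and each admits a non-zero map to $H'$. Since $H'$ is prime, $N\otimes_{H'}M\neq0$.

But this is the cohomology of $T^*\otimes^L_{H'}T\cong H$ in degree $a-b$, so $a=b$. Now $M$ has finite projective dimension over $H$ and $\mathrm{Ext}^{>0}_H(M,H)=0$, so it is projective. It is a generator because $H$ is simple, and its endomorphism algebra is $H'$. This gives (c).

## 3. Explicit computations in cyclic homology

**3.1.** In this section we prove (A), writing $H=H_c$. Let $G$ act diagonally on $\Lambda^mV\otimes H$, and consider the projective bimodules $H\otimes_{\mathbb CG}(\Lambda^mV\otimes H)$ with the maps
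$$\partial(a\otimes v_1\wedge\dots\wedge v_m\otimes b)=\sum_i(-1)^{i+1}\big(av_i\otimes\zeta_i\otimes b-a\otimes\zeta_i\otimes v_ib\big),$$
where $\zeta_i$ is the exterior product with $v_i$ omitted. By (1), $\partial^2(a\otimes\zeta\otimes b)$ is, up to sign,
$$\sum_s c(s)\big(as\otimes\iota_{\omega_s}\zeta\otimes b-a\otimes\iota_{\omega_s}\zeta\otimes sb\big).$$
This vanishes because the contraction $\iota_{\omega_s}\zeta$ lies in $\Lambda^\bullet V^s$. The associated graded complex is the Koszul resolution of $\operatorname{gr}H$, so we have a resolution of $H$.

It follows that $HH_m(\operatorname{gr}H)=0$ for $m>2n$, and that $HH_{2n}(H)$ is the space of $G$-invariant elements of $H$ which commute with $V$. This is the centre of $H$, which is $\mathbb C$ [BG, Proposition 7.2].

**3.2.** We first bound the kernel, by the filtration argument of Block [Bl]. In positive weight, $HC_m(\operatorname{gr}H)$ embeds in $HH_{m+1}(\operatorname{gr}H)$ [Lod, Theorem 4.1.13], so it vanishes for $m\geq2n$. Hence the quotient of the cyclic complex of $H$ by that of $\mathbb CG$ has no homology in degrees $\ge2n$, and $HC_{2n}(\mathbb CG)\to HC_{2n}(H)$ is bijective.

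Thus $\mathrm{ch}:R(G)_{\mathbb C}\to HC_{2n}(H)$ is bijective. It identifies the kernel in (A) with the kernel of the periodicity map $HC_{2n}(H)\to HC_{2n-2}(H)$. The latter is the image of $HH_{2n}(H)$, so its dimension is at most one.

**3.3.** As $\mathbb CG$ is separable, we may compute cyclic homology with the normalized mixed complex $(\bar C_\bullet,b,B)$ relative to it; cf. [Lod, Theorem 1.2.13]. In $\bar C_m$, elements of $\mathbb CG$ move across tensor signs, and $a_0\otimes\dots\otimes a_m$ is zero if $a_i\in\mathbb CG$ for some $i>0$.

The higher components of the Chern character of an idempotent of $\mathbb CG$ vanish in this complex. So $\mathrm{ch}(f)$ is represented in $\bar C_{2n-2}\oplus\dots\oplus\bar C_2\oplus\bar C_0$ by
$$|G|^{-1}\sum_g f(g^{-1})\,g\in\bar C_0.\tag{7}$$

Fix a basis $v_1,\dots,v_{2n}$ of $V$. For $0\le m\le 2n$, put
$$z_m=\sum_{\sigma\in S_{2n}}\operatorname{sgn}(\sigma)\,\big(v_{\sigma(1)}\cdots v_{\sigma(2n-m)}\big)\otimes v_{\sigma(2n-m+1)}\otimes\dots\otimes v_{\sigma(2n)}\in\bar C_m.$$
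In such an alternating sum, a product of two adjacent vectors may be replaced by half their commutator, which lies in $\mathbb CG$. Moving the last vector to the front changes the sign. We claim that, for odd $m$,
$$bz_m=2z_{m-1},\qquad Bz_m=(m+1)z_{m+1}.\tag{8}$$

In $bz_m$, the inner faces vanish by normalization, and each of the two outer faces contributes $z_{m-1}$. In each of the $m+1$ terms of $Bz_m$, the sign in the definition of $B$ cancels the sign of the rotation. What remains is the alternating sum of the tensors
$$1\otimes v\otimes\dots\otimes v\otimes(v\cdots v)\otimes v\otimes\dots\otimes v,$$
with indices $\sigma(1),\dots,\sigma(2n)$ in order, and with a product of odd length in the parentheses. Moving pairs of adjacent vectors to the left across the tensor signs turns this into $z_{m+1}$. This proves (8).

In the complex computing $HC_{2n-2}(H)$, the elements $2z_{m-1}+(m+1)z_{m+1}$ for odd $m<2n-1$ are therefore boundaries, and so is $2z_{2n-2}$. Hence $z_0$ is a boundary. For $G=1$ this is the familiar comparison between the unit and the fundamental cycle of the Weyl algebra; cf. [NT].

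**3.4.** Give $\hom(\Lambda^\bullet V,\mathbb CG)$ the shuffle product, which is the cup product used in [SA]. Then $z_0=\kappa^n(v_1,\dots,v_{2n})$. Write
$$\kappa^n=\omega^n\sum_g\varpi_c(g^{-1})\,g.$$
Since $\kappa$ is equivariant, $\varpi_c$ is a class function. By (7) and the end of 3.3, it lies in the kernel of $\mathrm{ch}$.

Expanding (1) gives
$$\kappa^n=\sum_{l=0}^n\binom nl\,\omega^{n-l}\sum_{s_1,\dots,s_l}c(s_1)\cdots c(s_l)\;\omega_{s_1}\cdots\omega_{s_l}\;s_1\cdots s_l.$$
Suppose that $\omega_{s_1}\cdots\omega_{s_l}\neq0$, and let $g=s_1\cdots s_l$. Then $\bigcap V^{s_i}$ has codimension $2l$, and so the planes $(1-s_i)V=(V^{s_i})^\perp$ are independent. The identity
$$1-g=\sum_i(1-s_i)\,s_{i+1}\cdots s_l$$
now shows that a vector fixed by $g$ is fixed by $s_l$, then by $s_{l-1}$, and so on. Thus $d(g)=2l$.

Consequently only $l=0$ contributes to the coefficient of $1$, and only $l=1$ to that of $s\in\mathcal S$. As $n\,\omega^{n-1}\omega_s=\omega^n$, we find $\varpi_c(1)=1$ and $\varpi_c(s^{-1})=c(s)$. Together with 3.2, this proves (A).

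## 4. Explicit computations in positive characteristic

**4.1.** We may assume that $G$ and $G'$ consist of matrices with algebraic entries in symplectic bases. Fix a finitely generated ring $R_0\subset\overline{\mathbb Q}$ which contains these entries, the inverse of $2|G||G'|$ and the $|G||G'|$-th roots of unity. We take it so large that the irreducible representations of both groups are defined over it, and that bases of $Q(G)$ and $Q(G')$ are bases of the respective modules of $R_0$-valued parameters.

The algebras $H_c$ make sense over any commutative $R_0$-algebra, with the same description of $\operatorname{gr}H_c$. Over an algebraically closed field, Brauer characters identify $K_0(H_c)$ with $R(G)$ as before.

**4.2.** *A two-sided tilting complex $T$ between $H$ and $H'$ is defined over a finitely generated ring $R$, with $R_0\subset R\subset\mathbb C$, such that every specialization to an algebraically closed field is a two-sided tilting complex and induces the same map $R(G)\to R(G')$.*

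Indeed, $H'\otimes H^{\mathrm{op}}$ is Noetherian of finite global dimension. So $T$ is a perfect complex of bimodules, and comes from such a complex $T_R$ over some $R$, which we may take to be regular.

Each cohomology bimodule of $T_R$ is finitely generated, and over the fraction field of $R$ it is finitely generated as a left module. Choose a finite set which generates it in both senses. After inverting an element of $R$, the left submodule generated by this set is stable under right multiplication by the finitely many generators of $H_R$, so it is everything. The same argument applies on the right. Thus $T_R$ becomes perfect on each side.

The cones of the homothety maps from $H_R$ to $\mathrm{RHom}_{H'_R}(T_R,T_R)$ and from $H'_R$ to $\mathrm{RHom}_{H_R}(T_R,T_R)$ then have bounded cohomology, finitely generated over $H_R$ and $H'_R$ respectively. They vanish over $\mathbb C$, so they vanish after one more element is inverted. Perfectness on each side and the vanishing of these cones characterize two-sided tilting complexes, and survive base change.

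Finally, $K_0$ commutes with directed unions of rings. So the finitely many relations which give the matrix of $T$ on $K_0$ hold once $R$ is large enough.

**4.3.** *For all sufficiently large $p$, all homomorphisms $R_0\to\mathbb F_p$ and all $\mathbb F_p$-valued parameters $c$, the algebras $H_c$ and $H_0$ are derived equivalent over $k=\overline{\mathbb F}_p$.*

To see this, fix $\beta\in Q(G)$. Let $Y$ be an integral closed subscheme of the affine space of parameters over $R_0$, whose function field has characteristic zero. Embed $\mathcal O(Y)$ in $\mathbb C$ over $R_0$, and apply (6) and 4.2 to the resulting complex parameter. By Chevalley's theorem, $H_c$ and $H_{c+\beta}$ are derived equivalent at all geometric points of a dense open subset of $Y$.

By Noetherian induction, they are derived equivalent at all geometric points outside finitely many characteristics. Let $\beta$ run over a basis of $Q(G)$. Every $\mathbb F_p$-valued parameter is a sum of reductions of these $\beta$, and the assertion follows.

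**4.4.** Until 4.9, we fix $R_0\to\mathbb F_p$ with $p$ large and work over $k$, and $H=H_c$ has an $\mathbb F_p$-valued parameter. Note that $p\equiv1\pmod{|G||G'|}$.

Let $C=(\operatorname{Sym}V)^p$. This is a polynomial ring on a copy of the $G$-module $V$, because $V$ is defined over $\mathbb F_p$. It is also the centre of $A_n$, over which $A_n$ is an Azumaya algebra.

A theorem of Etingof states that the centre $Z$ of $H$ satisfies $\operatorname{gr}Z=C^G$; see [BFG, Appendix] and [BC, Theorem 2.3]. The latter reference assumes that $G$ equals $G^\circ=\langle\mathcal S\rangle$. In general, projection onto $H^\circ=H_c(V,G^\circ)$ along the other cosets preserves $Z$, and the symbol of a central element lies in $\operatorname{Sym}V$. Hence $Z=Z(H^\circ)^G$, and the statement follows.

We claim that *there is a filtered isomorphism $C^G\to Z$ which induces the identity on associated graded algebras.* By 4.3, we already know that $Z$ and $C^G$ are abstractly isomorphic.

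Write $T^1$ for first cotangent cohomology. The module $T^1(C^G)$ is supported on the singular locus, which has codimension at least $2$. Schlessinger's depth argument [Sch] shows that it has no associated prime of height $\ge3$. Indeed, a presentation of $C^G$ with $N$ generators and ideal $I$ gives an exact sequence
$$0\to\operatorname{Der}(C^G)\to(C^G)^N\to\operatorname{Hom}(I/I^2,C^G)\to T^1(C^G)\to0.$$
Since $G$ acts freely in codimension one, $\operatorname{Der}(C^G)=\operatorname{Der}(C)^G$, which is maximal Cohen–Macaulay. At a prime of height $\geq3$, the image of $(C^G)^N$ therefore has depth $\ge2$. The next term is torsion-free, so $T^1(C^G)$ has positive depth there.

Divide the degrees in $Z$ and $C^G$ by $p$. Let $\mathcal Z$ be the Rees algebra of $Z$, and $\mathcal T=T^1(\mathcal Z/k[t])$. There is an exact sequence of graded modules
$$\operatorname{Der}_{k[t]}(\mathcal Z)\to\operatorname{Der}(C^G)\to\mathcal T\xrightarrow{\,t\,}\mathcal T\to T^1(C^G).$$
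Let $\mathcal T_0$ be the $t$-power torsion of $\mathcal T$. Then $\mathcal T/\mathcal T_0$ is the Rees module of a good filtration on $T^1(Z)$. So the submodule $\mathcal T/t\mathcal T$ of $T^1(C^G)$ is an extension of $\operatorname{gr}T^1(Z)$ by $\mathcal T_0/t\mathcal T_0$.

For a module supported in codimension $\geq2$, let $\ell$ be the sum of its lengths at the primes of height $2$. Passing to an associated graded module preserves dimension, so a prime filtration shows that
$$\ell(\operatorname{gr}T^1(Z))\ge\ell(T^1(Z))=\ell(T^1(C^G)).$$
Hence $\ell(\mathcal T_0/t\mathcal T_0)=0$. By what we proved about associated primes, $\mathcal T_0/t\mathcal T_0=0$, and so $\mathcal T_0=0$.

The Euler derivation of $C^G$ thus lifts to a derivation of $Z$ which preserves the filtration. In filtration degrees $<p$ this lift is diagonalizable, and its eigenspace for the eigenvalue $m$ maps bijectively onto $\operatorname{gr}_mZ$.

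As $p$ is large, $C^G$ has a presentation with generators and relations of degree $<p$, obtained by reducing one over $R_0$. Lift the generators to eigenvectors. A relation of degree $m$ then evaluates to an element of the $m$-eigenspace of filtration degree $<m$, that is, to zero. This proves the claim, and from now on we identify $Z$ with $C^G$ in this way.

**4.5.** Let $\Psi:D^b(H)\to D^b(H_0(V',G'))$ be an equivalence. In 4.5–4.9 we prove that *the complex pairs $(V,G)$ and $(V',G')$ can be identified so that $\Psi_*$ or $-\Psi_*$ is admissible.*

The action of the centres on the tilting complex $\Psi(H)$ gives an isomorphism $\psi:C'^{G'}\to C^G$ [R1, Proposition 9.2]. Since $G'$ contains no pseudo-reflections, $\operatorname{Spec}C'$ is a $G'$-torsor over the smooth locus of $\operatorname{Spec}C'^{G'}$. Pull this torsor back to the corresponding open subset of $\operatorname{Spec}C$, whose complement has codimension at least $2$. It extends to $\operatorname{Spec}C$ by purity. It is trivial because affine space has no non-trivial connected étale Galois covering of degree prime to $p$.

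A section extends $\psi$ to a finite map $\tilde\psi:C'\to C$ of degree $|G|/|G'|$. By symmetry this degree is $1$. So $\tilde\psi$ is an isomorphism, equivariant for an isomorphism of Galois groups $\alpha:G\to G'$.

Its differential at the origin shows that $V\cong\alpha^*V'$ over $k$, and hence over $\mathbb C$. Isomorphic complex symplectic representations of a finite group are symplectically isomorphic, so $\alpha$ comes from an isomorphism of pairs. We use it to identify $G'$ with $G$, and write $\Theta=\Psi_*\in\operatorname{Aut}R(G)$.

**4.6.** Let $\mathcal H$ be the Rees algebra of $H$. By 4.4, it is a finite algebra over $C^G[t]$, and
$$\mathcal H/t\mathcal H=\operatorname{Sym}V\rtimes G,\qquad \mathcal H[t^{-1}]=H\otimes_{C^G,\tau}C^G[t^{\pm1}].$$
Here $\tau$ is the equivariant automorphism of $C[t^{\pm1}]$ which fixes $t$ and multiplies an element of $C\cap\operatorname{Sym}^iV$ by $t^{-i}$.

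Fix a Kleinian subgroup $\Gamma$, so that $V=V^\Gamma\oplus U$. Let $\xi,\eta$ be a basis of $U$ defined over $\mathbb F_p$, and put $x=\xi^p$, $y=\eta^p$. Let $F$ be the fraction field of $(\operatorname{Sym}V^\Gamma)^p$, let $K=F((t))$, and set
$$\mathcal O=F[[x,y,t]]^\Gamma,\qquad O_0=\mathcal O/t\mathcal O=F[[x,y]]^\Gamma,\qquad O_1=K[[x,y]]^\Gamma.$$
Thus $O_1$ is the completed local ring of $\mathcal O$ at the prime $x=y=0$.

The prime $(x,y)$ of $C$ has inertia group $\Gamma$, so $C^\Gamma$ is étale over $C^G$ there. Hence $\mathcal O$ is flat over $C^G[t]$, and
$$C[t]\otimes_{C^G[t]}\mathcal O\cong\prod_{G/\Gamma}F[[x,y,t]]\tag{9}$$
is the $G$-algebra induced from the $\Gamma$-algebra $F[[x,y,t]]$.

Put $\mathcal A=\mathcal H\otimes_{C^G[t]}\mathcal O$ and $\mathcal A_i=\mathcal A\otimes_{\mathcal O}O_i$. The idempotent of the first factor in (9) gives a Morita equivalence between $\mathcal A_0$ and
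$$\Lambda_0=F^{1/p}[[\xi,\eta]]\rtimes\Gamma,\qquad [F^{1/p}:F]=p^{2n-2}.$$
In particular $\mathcal A$ has finite global dimension, since $t$ is a regular central element of its radical. Idempotents lift, so $K_0(\mathcal A)=K_0(\Lambda_0)=R(\Gamma)$. The module $\mathcal A\otimes_{kG}E$ has class $E|_\Gamma$.

**4.7.** Next we describe $\mathcal A_1=H\otimes_{C^G,\tau}O_1$. Flat base change of the tilting complex $\Psi(H)$ [R2, Theorem 2.1] gives an $O_1$-linear derived equivalence between $\mathcal A_1$ and $(A_n\rtimes G)\otimes_{C'^G}O_1$. By (9), the latter algebra is Morita equivalent to
$$\big(A_n\otimes_{C'}K[[x,y]]\big)\rtimes\Gamma,$$
where $C'$ acts through $\tau\tilde\psi$.

Write $A_n=A_{n-1}\otimes A_1$ according to the decomposition $V'=V'^\Gamma\oplus U'$. The centre of $A_{n-1}$ is $\Gamma$-invariant, so it maps to $O_1$. The resulting Azumaya $O_1$-algebra has the form $M_r(D)$, where the residue algebra of $D$ is a division algebra of some degree $m$, and $rm=p^{n-1}$.

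The centre of $A_1$ is $k[x',y']$, and by equivariance $x'$ and $y'$ map into the maximal ideal of $K[[x,y]]$. The completion of $A_1$ at $(x',y')$ is a matrix algebra. Since $p\nmid|\Gamma|$, its residue algebra $M_p(k)$ has a $\Gamma$-stable lift. So this completion is equivariantly isomorphic to $\operatorname{End}_k(M)\otimes k[[x',y']]$, where $M$ is a $p$-dimensional representation of $\Gamma$; here we use $\mathrm{PGL}_p(k)=\mathrm{SL}_p(k)$.

Removing the two matrix factors, we obtain an $O_1$-linear derived equivalence between $\mathcal A_1$ and
$$\Lambda_1=D\otimes_{O_1}\big(K[[x,y]]\rtimes\Gamma\big).$$
Let $j$ be the composite
$$R(\Gamma)=K_0(\mathcal A)\to K_0(\mathcal A_1)\cong K_0(\Lambda_1)=R(\Gamma),$$
and let $\mu$ be the character of $M^*$. The $(A_n\rtimes G)$-module $A_n\otimes E$ gives the class $r\mu\cdot E|_\Gamma$ over $\Lambda_1$. Therefore
$$j(f|_\Gamma)=r\mu\cdot(\Theta f)|_\Gamma\qquad\text{for all }f\in R(G).\tag{10}$$

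The product $\mu\mu^\vee$ is the character of $k[\xi,\eta]/(\xi^p,\eta^p)$. Since $p\equiv1\pmod{|\Gamma|}$, it takes the value $1$ on $\Gamma\setminus1$. So multiplication by $\mu$ is an isometry of $Q_\Gamma$. Moreover $\det(\mu f)=(\det f)^p=\det f$ for $f\in P_\Gamma$. By (4), *multiplication by $\mu$ acts on $P_\Gamma$ as an element of $W_\Gamma$.*

**4.8.** We now show that *$r=1$ and $j$ restricts to an isometry of $Q_\Gamma$.*

The simple $\Lambda_i$-modules are the tops of the indecomposable projectives, so the Grothendieck group of finite length $\Lambda_i$-modules is again $R(\Gamma)$. The Koszul resolution in two variables shows that a finite length module of class $h$ has class $\Delta h$ in $K_0(\Lambda_i)$. The homomorphisms to it from a projective of class $f$ form an $O_i$-module of length $p^{2n-2}\langle f,h\rangle$ if $i=0$, and $m^2\langle f,h\rangle$ if $i=1$.

The equivalence of 4.7 is $O_1$-linear, so it preserves complexes with cohomology of finite length. We use it to transport the statements about $\Lambda_1$ to $\mathcal A_1$, reading lengths as Euler characteristics.

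For each simple $\mathcal A_1$-module $L$, choose a finitely generated $\mathcal A$-submodule $\mathcal L$ which spans it over $K$. Then $\mathcal L$ is a free $F[[t]]$-module of finite rank and $\mathcal L\otimes_{\mathcal O}O_1=L$. The assignment $[L]\mapsto[\mathcal L/t\mathcal L]$ extends additively to a map $a:R(\Gamma)\to R(\Gamma)$. For all $f,h\in R(\Gamma)$ we have
$$m^2\langle jf,h\rangle=p^{2n-2}\langle f,ah\rangle,\qquad j(\Delta\cdot ah)=\Delta h.\tag{11}$$
The first identity compares the two fibres of the free $F[[t]]$-module $\operatorname{Hom}_{\mathcal A}(\mathcal P,\mathcal L)$, for $\mathcal P$ projective. The second holds because a finite projective resolution of $\mathcal L$ induces resolutions of both $\mathcal L/t\mathcal L$ and $L$.

Combining them gives
$$\langle\Delta h,h'\rangle=r^2\langle\Delta\cdot ah,ah'\rangle.$$
If $h=h'$ is irreducible, the left side is $2$. Hence $r=1$ and $m=p^{n-1}$. Now $\Delta h\mapsto\Delta\cdot ah$ is a well-defined isometric map of the definite lattice $Q_\Gamma$ to itself, and so it is bijective. By (11), its inverse is the restriction of $j$. In particular $j$ also preserves $P_\Gamma$.

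**4.9.** It remains to exclude diagram automorphisms. Over each of the rings $\mathcal O$, $O_0$, $O_1$, write $\operatorname{cov}(E)$ for the class of the module of $\Gamma$-invariants in the tensor product of $E$ with the corresponding power series ring. We take this class in the Grothendieck group of finitely generated modules, and extend $\operatorname{cov}$ additively to $R(\Gamma)$.

The group $\Gamma$ acts freely in codimension one, so the divisor class group of $O_i$ is the group of linear characters of $\Gamma$. The rank and the divisor class of $\operatorname{cov}(h)$ over $O_i$ are $h(1)$ and $\det h$.

Over $\mathcal O$, every class has the form $\operatorname{cov}(h)$. Indeed, given a module $N$, take invariants in a finite equivariant free resolution of $F[[x,y,t]]\otimes_{\mathcal O}N$. If $N$ has no $t$-torsion, it follows that $N/tN$ and $N\otimes O_1$ have the same rank and the same divisor class.

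Apply this to $N=\operatorname{Hom}_{\mathcal A}(\mathcal P,\mathcal P')$, for projectives of classes $f$ and $f'$. Computing over $\Lambda_0$ and $\Lambda_1$ gives
$$[N/tN]=\operatorname{cov}(\nu f^\vee f'),\qquad [N\otimes O_1]=\operatorname{cov}\big(p^{2n-2}(jf)^\vee\, jf'\big),$$
where $\nu$ is the character of the $F$-space $F^{1/p}[\xi,\eta]/(x,y)$, of degree $p^{2n}$. By bilinearity, the two virtual characters in parentheses have equal degrees and determinants for all $f,f'\in R(\Gamma)$.

Comparing degrees gives a sign $\varepsilon$ such that $(jf)(1)=\varepsilon p\,f(1)$ for all $f$. Comparing determinants for $f=1$ and $f'\in P_\Gamma$ gives
$$(\det f')^{p^{2n}}=(\det jf')^{\varepsilon p^{2n-1}},$$
that is, $\det f'=\det(\varepsilon jf')$. By 4.8 and (4), $\varepsilon j$ acts on $P_\Gamma$ as an element of $W_\Gamma$.

Evaluating (10) at $1$, we get $(\Theta f)(1)=\varepsilon f(1)$. In particular $\varepsilon$ does not depend on $\Gamma$. By (10) and the end of 4.7, there is $u\in W_\Gamma$ such that $(\varepsilon\Theta f)|_\Gamma=u(f|_\Gamma)$ whenever $f(1)=0$. Extend $u$ from $P_\Gamma$ to $R(\Gamma)=\mathbb Z1\oplus P_\Gamma$ by sending $1$ to $\varepsilon\Theta(1)|_\Gamma$. The extension lies in $W^e_\Gamma$, and the equality now holds for all $f$. Thus $\varepsilon\Theta$ is admissible, as asserted in 4.5.

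**4.10.** Finally, let $\Phi$ be a standard equivalence over $\mathbb C$ as in (B), and choose $R$ as in 4.2, containing the values of $c$ and $c'$. There are homomorphisms $R\to\mathbb F_p$ with $p$ arbitrarily large, because $R$ maps to a number field and a number field has infinitely many primes of degree one.

Choose one. Over $k$ we obtain an equivalence $\Phi_k:D^b(H_k)\to D^b(H'_k)$ which induces $\Phi_*$. By 4.3, there is also an equivalence $\Psi:D^b(H'_k)\to D^b(H_0(V',G')_k)$.

Apply 4.5 to $\Psi$ and to $\Psi\Phi_k$. Each of $\Psi_*$ and $\Psi_*\Phi_*$ is, up to sign, the composite of an admissible automorphism and a map induced by an isomorphism of complex pairs. By 2.2, the same is true of $\Phi_*$. This establishes (B), and with it Theorem 1.6. $\square$

## 5. Some examples

**5.1.** The algebra $A_n\rtimes G$ is Morita equivalent to $A_n^G$. So two algebras of invariants $A_n^G$ and $A_n^{G'}$ are derived equivalent only if $G$ and $G'$ are conjugate in $\mathrm{Sp}_{2n}(\mathbb C)$. As observed in [SA], the dimensions of their Hochschild cohomology groups do not even determine the abstract group.

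**5.2.** Let $G\subset\mathrm{GL}(\mathfrak h)$ be a complex reflection group and $V=\mathfrak h\oplus\mathfrak h^*$, so that $H_c$ is a rational Cherednik algebra. The Kleinian subgroups are the cyclic pointwise stabilizers of the reflecting hyperplanes, and each is centralized by its normalizer. Any choice of linear characters of their representatives extends to $G$. So the transformations $c\mapsto\chi\cdot w(c)$ make up the whole group $\prod_\Gamma W^e_\Gamma$.

If $\Gamma$ has order $l$, choose numbers $a_1,\dots,a_l$ with $a_i-a_{i+1}=\langle c_\Gamma,\det_{\mathfrak h}^i\rangle$ for $1\le i<l$. They are determined up to a common summand, and $W^e_\Gamma$ acts on them by permutations and integer translations. Its orbits are therefore described by the multiset
$$q_\Gamma(c)=\{e^{2\pi\sqrt{-1}\,a_1},\dots,e^{2\pi\sqrt{-1}\,a_l}\},$$
taken up to a common factor. Up to conventions, these are the parameters of the Hecke algebra of $G$.

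Thus $H_c$ and $H_{c'}$ are derived equivalent exactly when, after an automorphism of $(V,G)$, the multisets $q_\Gamma(c)$ and $q_\Gamma(c')$ are proportional for every $\Gamma$.

**5.3.** Let $G$ be an irreducible finite Coxeter group, and write $c=-2\mathbf k$, so that $\mathbf k$ is the multiplicity function of [BEG1]. An automorphism of the pair can exchange two classes of reflections only in types $F_4$ and $I_2(2m)$, the latter including $B_2$ and $G_2$. Up to this exchange:

- the algebras with multiplicities $\mathbf k$ and $\mathbf k'$ are isomorphic if and only if $\mathbf k'(s)=\pm\mathbf k(s)$ for every $s$;
- they are derived equivalent if and only if $\mathbf k'(s)\in\pm\mathbf k(s)+\mathbb Z$ for every $s$.

The signs may depend on the class of $s$. When the Hecke algebra is semisimple, $H_c$ is simple [BEG1, Theorem 3.1], so the second condition also describes Morita equivalence. This extends the Morita classification of [BEG2] to all finite Coxeter groups and all regular parameters.

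**5.4.** In general the theorem is not a collection of independent conditions on the Kleinian subgroups. Let $G\subset\mathrm{Sp}_4(\mathbb C)$ be the group of order $32$ studied in [BS]. It is generated by five anticommuting involutions $s_1,\dots,s_5$ whose product is $\pm1$, and $\mathcal S$ consists of the five classes $\{\pm s_i\}$.

Put $\lambda_i=(1-c(s_i))/2$. The group $W^a(G)$ acts on the $\lambda_i$ by sign changes and even translations. A linear character replaces $\lambda_i$ by $1-\lambda_i$ for an even number of indices, and automorphisms of the pair only permute the indices. So the translations which occur are exactly the integer vectors with even sum.

If $1,\lambda_1,\dots,\lambda_5$ are linearly independent over $\mathbb Q$, adding $1$ to $\lambda_1$ therefore changes the derived category, although each $c_\Gamma$ stays in its $W^e_\Gamma$-orbit. In particular, the image of $\operatorname{Pic}(X^{\mathrm{reg}})$ can be smaller than the sum of the coweight lattices, contrary to a remark in §2.2 of the arXiv version of [L3]. We did not use that remark: (6) needs only the classes of exceptional divisors.

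## References

[BC] K. A. Brown, K. Changtong, *Symplectic reflection algebras in positive characteristic*, Proc. Edinb. Math. Soc. 53 (2010); arXiv:0709.2338.

[BEG1] Yu. Berest, P. Etingof, V. Ginzburg, *Cherednik algebras and differential operators on quasi-invariants*, Duke Math. J. 118 (2003).

[BEG2] Yu. Berest, P. Etingof, V. Ginzburg, *Morita equivalence of Cherednik algebras*, J. reine angew. Math. 568 (2004); arXiv:math/0207295.

[BFG] R. Bezrukavnikov, M. Finkelberg, V. Ginzburg, *Cherednik algebras and Hilbert schemes in characteristic $p$*, with an appendix by P. Etingof, Represent. Theory 10 (2006).

[BG] K. A. Brown, I. Gordon, *Poisson orders, symplectic reflection algebras and representation theory*, J. reine angew. Math. 559 (2003).

[BK] R. Bezrukavnikov, D. Kaledin, *McKay equivalence for symplectic resolutions of quotient singularities*, Proc. Steklov Inst. Math. 246 (2004).

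[Bl] J. Block, *Cyclic homology of filtered algebras*, K-Theory 1 (1987).

[BS] G. Bellamy, T. Schedler, *A new linear quotient of $\mathbb C^4$ admitting a symplectic resolution*, Math. Z. 273 (2013).

[CBH] W. Crawley-Boevey, M. P. Holland, *Noncommutative deformations of Kleinian singularities*, Duke Math. J. 92 (1998).

[D] J. Dixmier, *Quotients simples de l'algèbre enveloppante de $\mathfrak{sl}_2$*, J. Algebra 24 (1973).

[EG] P. Etingof, V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002).

[H] T. J. Hodges, *Morita equivalence of primitive factors of $U(\mathfrak{sl}(2))$*, Contemp. Math. 139 (1992).

[K] B. Keller, *Invariance and localization for cyclic homology of DG algebras*, J. Pure Appl. Algebra 123 (1998).

[KL] G. Krause, T. Lenagan, *Growth of Algebras and Gelfand–Kirillov Dimension*, revised edition, AMS, 2000.

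[L1] I. Losev, *Completions of symplectic reflection algebras*, Selecta Math. 18 (2012).

[L2] I. Losev, *Deformations of symplectic singularities and orbit method for semisimple Lie algebras*, Selecta Math. 28 (2022).

[L3] I. Losev, *Derived equivalences for symplectic reflection algebras*, Int. Math. Res. Not. (2021); arXiv:1704.05144.

[Lod] J.-L. Loday, *Cyclic Homology*, second edition, Springer, 1998.

[NT] R. Nest, B. Tsygan, *Algebraic index theorem*, Comm. Math. Phys. 172 (1995).

[Q] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341, Springer, 1973.

[R1] J. Rickard, *Morita theory for derived categories*, J. London Math. Soc. 39 (1989).

[R2] J. Rickard, *Derived equivalences as derived functors*, J. London Math. Soc. 43 (1991).

[SA] M. Suárez-Álvarez, *Algebra structure on the Hochschild cohomology of the ring of invariants of a Weyl algebra under a finite group*, J. Algebra 248 (2002).

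[Sch] M. Schlessinger, *Rigidity of quotient singularities*, Invent. Math. 14 (1971).

[St] J. T. Stafford, *Homological properties of the enveloping algebra $U(\mathrm{Sl}_2)$*, Math. Proc. Cambridge Philos. Soc. 91 (1982).

[T1] A. Tikaradze, *Derived invariants of the fixed ring of enveloping algebras of semisimple Lie algebras*, Math. Z. 297 (2021).

[T2] A. Tikaradze, *Morita equivalence of deformations of Kleinian singularities*, arXiv:2204.13647.

[T3] A. Tikaradze, *Morita equivalence problem for symplectic reflection algebras*, arXiv:2404.03811.
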